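\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\NC}{\mathrm{NC}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
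\numberwithin{equation}{section}

\title[Fractal restrictions of arithmetic eigenfunctions]{Restrictions of arithmetic eigenfunctions to arbitrary fractal measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\psi$ be a Hecke--Maass form with spectral parameter $\la$ on a compact arithmetic hyperbolic surface $X$, and let $\mu$ be any Borel measure on $X$ of dimension $\alpha\in(0,2]$. We prove a power saving over the sharp local bound for $\|\psi\|_{L^q(\mu)}$ for all $\alpha$ and all $q\ge2$, apart from two pairs $(\alpha,q)$. At $(2,2)$ no saving is possible. At the critical pair $(1/2,2)$ we obtain a saving whenever the support of $\mu$ has upper box dimension less than one.

The main ingredient is a non-concentration theorem in phase space: for every $\eta>0$, any set of geodesics of measure $\la^{-\eta}$ carries only $O(\la^{-\delta})$ of the mass of $\psi$, with $\delta=\delta(\eta)>0$. It is proved by induction on the frequency, without counting Hecke returns.
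\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that arithmetic eigenfunctions beat the local restriction bounds for fractal measures whose supports need not have any geometric structure.

Let $M$ be a compact Riemannian surface, and let $e_\la$ be an $L^2$-normalized solution of $(\Delta+\la^2)e_\la=0$. Sharp bounds for the $L^q$ norms of $e_\la$ were found by Sogge \cite{Sog88} on $M$ itself, and by Burq, G\'erard and Tzvetkov \cite{BGT07} on curves. Both belong to a family of estimates indexed by a dimension. A Borel measure $\mu$ is said to have \emph{dimension $\alpha$} if
\begin{equation}\label{eq: Frostman}
\mu(B(x,r))\le C_\mu r^\alpha\qquad\text{for all }x\text{ and all }r>0.
\end{equation}
The study of $\|e_\la\|_{L^q(\mu)}$ for such measures was begun by Eswarathasan and Pramanik, and the remaining exponents were determined by Gao, Miao and Xi.

\begin{theorem}[\cite{EP22,GMX24}]
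If $\mu$ has dimension $\alpha\in(0,2]$ and $2\le q\le\infty$, then
\begin{equation}\label{eq: local}
\|e_\la\|_{L^q(\mu)}\lesssim_\e\la^{\gamma(\alpha,q)+\e},\qquad
\gamma(\alpha,q)=\max\Big\{\frac12-\frac\alpha q,\ \frac14-\frac{(\alpha-1)_+}{2q}\Big\}.
\end{equation}
The exponent $\gamma(\alpha,q)$ cannot be lowered on the round sphere.
\end{theorem}

\subsection{Power savings on arithmetic surfaces}
Let $X=\Gamma\backslash\BH$ be the compact surface attached to an Eichler order in an indefinite quaternion division algebra over $\BQ$; see Section~\ref{sec: arithmetic}. Let $\psi$ be an $L^2$-normalized Hecke--Maass form on $X$, with $\Delta\psi+(\frac14+\la^2)\psi=0$ and $\la\ge2$.

Iwaniec and Sarnak \cite{IS95} proved that $\|\psi\|_\infty\lesssim_\e\la^{5/12+\e}$. For $q=2$ this improves \eqref{eq: local} when $\alpha<\frac16$. Marshall \cite{Mar16} obtained a power saving for arc length on a geodesic segment. Hou and Huang \cite{HH25} extended his theorem to all measures of dimension $\alpha\in(\frac12,1]$ supported on a geodesic segment, and singled out $\alpha=\frac12$ as a critical case. One can also use global bounds, through the inequality $\|\psi\|_{L^2(\mu)}\lesssim\la^{(2-\alpha)/p}\|\psi\|_p$. However, the $L^4$ and $L^6$ bounds of \cite{HK25,HH26} give no saving in this way, and neither would the optimal bound $\|\psi\|_4\lesssim_\e\la^\e$. We know of no earlier power saving in $L^2(\mu)$ for general measures of any dimension $\alpha\ge\frac16$.

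Our main result makes no assumption on the support of $\mu$.

\begin{theorem}\label{thm: main}
Let $\alpha\in(0,2]$ and $2\le q\le\infty$, with $(\alpha,q)\ne(\frac12,2),(2,2)$. There is $\delta=\delta(\alpha,q)>0$ such that for every Hecke--Maass form $\psi$ as above and every Borel measure $\mu$ on $X$ of dimension $\alpha$,
\[
\|\psi\|_{L^q(\mu)}\lesssim\la^{\gamma(\alpha,q)-\delta}.
\]
The implied constant depends only on $X$, $\alpha$, $q$ and $C_\mu$.
\end{theorem}

For example, the case $\alpha=1$ improves the exponents of \cite{BGT07} for general curves, for all $q$ and on every Lipschitz curve. The pair $(2,2)$ must be excluded, since $\gamma(2,2)=0$. At the critical pair we prove the following.

\begin{theorem}\label{thm: critical}
Let $d<1$. Suppose that $\mu$ has dimension $\frac12$, and that for each $r\in(0,1)$ its support can be covered by $C'_\mu r^{-d}$ balls of radius $r$. Then
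\[
\|\psi\|_{L^2(\mu)}\lesssim\la^{\frac14-\delta},
\]
where $\delta=\delta(d)>0$ and the implied constant depends only on $X$, $d$, $C_\mu$ and $C'_\mu$.
\end{theorem}

In particular, there is a power saving in $L^2(\mu)$ for every Ahlfors regular measure of every dimension $0<\alpha<2$.

These results have two limitations. First, our exponents $\delta$ are effective but very small. For the measures treated in \cite{Mar16,HH25} the exponents of those papers are much better, and the bound $\la^\e$ predicted by the sup-norm conjecture of \cite{IS95} remains far away. Second, we do not treat the pair $(\frac12,2)$ when the support of $\mu$ has upper box dimension at least one. Our method cannot exclude that $\psi$ resembles a sum of $\la^{1/2}$ zonal functions with well spread centers.

\subsection{A non-concentration theorem}
On a unit ball, $\psi$ is a sum of about $\la$ wave packets, each of which lives on the $\la^{-1/2}$-neighborhood of a geodesic. The Kakeya--Nikodym bounds of \cite{Mar16,HH26} control one such tube at a time. A general fractal measure interacts with nearly all of them, and we need to control any $\la^{1-\eta}$ tubes at once.

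Let $G=\PSL(2,\BR)$, and give $Y=\Gamma\backslash G$ its invariant probability measure. The matrices
\[
H=\begin{pmatrix}\frac12&0\\0&-\frac12\end{pmatrix},\qquad
E_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad
E_-=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
act on functions on $Y$ by differentiation along the geodesic flow and the two horocycle flows.

\begin{theorem}\label{thm: nonconcentration}
For every $\eta>0$ there is $\delta=\delta(\eta)>0$ with the following property. Let $\la\ge2$ and $\tau\in\BR$, and let $F\in C^\infty(Y)$ be an eigenfunction of the unramified Hecke operators such that
\[
\|F\|_2\le1,\qquad\|(H-i\tau)F\|_2\le\la^\delta,\qquad\|E_\pm F\|_2\le\la.
\]
Then for every Borel set $U\subset Y$ with $|U|\le\la^{-\eta}$,
\[
\int_U|F|^2\lesssim_{X,\eta}\la^{-\delta}.
\]
\end{theorem}

The theorem applies to the wave packet coefficients of $\psi$. It shows that, up to a wave of polynomially small $L^2$ norm, $\psi$ is a sum of wave packets none of which is much larger than average. For such sums, decoupling gives a better exponent than \eqref{eq: local}. The device of removing heavy wave packets and decoupling the rest is borrowed from Guth, Iosevich, Ou and Wang \cite{GIOW20}.

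The closest relatives of Theorem~\ref{thm: nonconcentration} are the entropy bound of Bourgain and Lindenstrauss \cite{BL03}, which concerns a single tube, and the equidistribution theorem of Lindenstrauss \cite{Lin06}, which concerns sets independent of $\la$. See also \cite{BrL13} for non-localization on regular graphs. As in \cite{BL03}, we use the Hecke operators to spread mass. Since $U$ is arbitrary, its Hecke returns cannot be counted, and we argue as follows. If $F$ concentrates on a small set, then the large part of $|F|$ correlates with representations on which a positive amplifier has a large eigenvalue. By the large sieve there are very few of these, so one of them contains a function that also concentrates on a small set. That function approximately solves a dispersive equation in one space variable. An $L^4$ estimate then forces its local $L^2$ averages to concentrate as well. These averages have polynomially smaller frequency, so we may repeat the argument until it contradicts the Sobolev inequality.

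Section~\ref{sec: packets} contains the local theory of wave packets. Section~\ref{sec: arithmetic} sets up the Hecke operators and bounds the exceptional spectrum of the amplifier. In Section~\ref{sec: dispersion} we carry out the step that lowers the frequency. Theorem~\ref{thm: nonconcentration} is proved in Section~\ref{sec: proof nonconcentration}, and Theorems~\ref{thm: main} and~\ref{thm: critical} are proved in Section~\ref{sec: proof main}.

\subsection{Notation}
We write $A\lesssim B$ or $A=O(B)$ for $|A|\le CB$, and $A\sim B$ for $A\lesssim B\lesssim A$. The constant may depend on $X$, on fixed exponents and cutoffs, and on $C_\mu$ and $C'_\mu$, but never on $\la$, which we may therefore take to be large. We put $x_+=\max(x,0)$ and $\widehat f(\xi)=\int f(x)e^{-ix\xi}dx$. We also put
\[
a(y)=\exp(yH),\qquad n(x)=\exp(xE_+),\qquad\bar n(x)=\exp(xE_-).
\]
The right regular representation on $Y$ is denoted by $\rho$, and $B_r$ is the ball of radius $r$ about $i\in\BH$.

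\section{Wave packets and local estimates}\label{sec: packets}

\subsection{The Poisson transform}
Let $s=\frac12+i\la$. We realize the spherical principal series $\pi_\la$ of $G$ on $L^2(\BR)$ by
\[
\pi_\la(g^{-1})v(b)=|g'(b)|^sv(gb),
\]
where $g$ acts on $b\in\BR$ as a fractional linear map. Functions in $C_c^\infty(\BR)$ are smooth vectors, and
\begin{equation}\label{eq: Lie action}
Hv=-(s+b\partial_b)v,\qquad E_+v=-\partial_bv,\qquad E_-v=(2sb+b^2\partial_b)v.
\end{equation}
For $z=x+iy\in\BH$ let
\[
\phi(z,b)=\log\frac{y}{(x-b)^2+y^2},\qquad e_z(b)=\pi^{-1/2}e^{s\phi(z,b)}.
\]
Then $e_z$ is a unit vector and $\pi_\la(g)e_z=e_{gz}$. Fix $\chi\in C_c^\infty((-2,2))$ with $\chi(b)+\chi(-1/b)=1$, and define
\[
\cP u(z)=\int\chi(b)e_z(b)u(b)\,db.
\]
This is an exact eigenfunction of $\Delta$ on $\BH$ with spectral parameter $\la$. For fixed $z$, the curve $b\mapsto\nabla_z\phi(z,b)$ runs along a circle with nonzero speed. Hence $\phi$ satisfies the Carleson--Sj\"olin condition
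\[
\det(\partial_b\nabla_z\phi,\ \partial_b^2\nabla_z\phi)\neq0 .
\]
We quote two results that hold for every such phase.

The first is the operator form of \eqref{eq: local}. It is \cite[Proposition 2.4]{GMX24}, together with the passage from weights to measures in \cite[\S2.4]{GMX24}.

\begin{lemma}\label{lem: GMX}
If $\nu$ is a measure of dimension $\alpha$ on $B_1$ and $2\le q\le\infty$, then
\[
\|\cP u\|_{L^q(\nu)}\lesssim_\e\la^{\gamma(\alpha,q)-\frac12+\e}\|u\|_2.
\]
\end{lemma}

The second is the variable coefficient form of the decoupling theorem of Bourgain and Demeter \cite{BD15}. The method of proof is due to Beltran, Hickman and Sogge \cite{BHS20}. For the phases considered here see \cite[\S5]{Sch22} or \cite[Theorem 1.3]{GGM25}, and also \cite[\S2]{ILX22}.

\begin{lemma}\label{lem: decoupling}
Let $\{\chi_\theta\}$ be a smooth partition of unity on $[-2,2]$ adapted to intervals $\theta$ of length $\sim\la^{-1/2}$. Then
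\[
\|\cP u\|_{L^6(B_2)}\lesssim_\e\la^{\frac16+\e}\Big(\sum_\theta\|\cP(\chi_\theta u)\|_{L^6(B_3)}^6\Big)^{1/6}+\la^{-1}\|u\|_2.
\]
\end{lemma}

\subsection{Wave packets}
Fix a real function $\beta\in C_c^\infty((-1,1))$ with $\sum_{m\in\BZ}\beta(x-m)^2=1$. For $m,k\in\BZ$ put
\[
v_{m,k}(b)=(2\pi)^{-1/2}\la^{1/4}\beta(\la^{1/2}b-m)e^{ik\la^{1/2}b}.
\]
These functions have norm at most one. Expanding $\beta(\la^{1/2}b-m)v(b)$ in a Fourier series shows that they form a Parseval frame. Thus
\begin{equation}\label{eq: frame}
v=\sum_{m,k}\langle v,v_{m,k}\rangle v_{m,k},\qquad\Big\|\sum_{m,k}c_{m,k}\overline{v_{m,k}}\Big\|_2^2\le\sum_{m,k}|c_{m,k}|^2 .
\end{equation}
If $v\in C_c^\infty(\BR)$, the first series converges in $C_c^\infty(\BR)$.

The wave packet $\cP\overline{v_{m,k}}$ vanishes unless $|m|\le3\la^{1/2}$. For such $m$, let $b_m=m\la^{-1/2}$ and $k_m(z)=\la^{1/2}\partial_b\phi(z,b_m)$. If $z\in B_3$, the substitution $b=b_m+\la^{-1/2}x$ and Taylor's formula give
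\begin{equation}\label{eq: packet}
\cP\overline{v_{m,k}}(z)=\la^{-1/4}\int e^{i(k_m(z)-k)x}A(x)\,dx\lesssim_N\la^{-1/4}(1+|k-k_m(z)|)^{-N},
\end{equation}
where the amplitude $A$ stays in a bounded subset of $C_c^\infty((-1,1))$. Choose $C_0$ so that $|\partial_b\phi|\le C_0/2$ on $B_3\times[-3,3]$, and let
\[
\cI=\{(m,k):|m|\le3\la^{1/2},\ |k|\le C_0\la^{1/2}\}.
\]
This set has $O(\la)$ elements.

\begin{lemma}\label{lem: localized}
For each $(m,k)\in\cI$ there is $h\in G$ such that $v=\pi_\la(h^{-1})v_{m,k}$ satisfies
\[
\|(H+i\la)v\|_2\lesssim1,\qquad\|E_\pm v\|_2\lesssim\la^{1/2}.
\]
\end{lemma}

\begin{proof}
Take $h=n(b_m)\bar n(y)$ with $y=k/(2\la^{1/2})=O(1)$. Up to a constant of modulus $(2\pi)^{-1/2}$,
\[
v(b)=\frac{\la^{1/4}}{1+yb}\,\beta\Big(\frac{\la^{1/2}b}{1+yb}\Big)\exp\Big(2i\la\Big[\frac{yb}{1+yb}-\log(1+yb)\Big]\Big).
\]
The expression in square brackets vanishes to second order at $b=0$. Hence $v(b)=\la^{1/4}\tilde\beta(\la^{1/2}b)$, where $\tilde\beta$ is supported in $[-2,2]$ and has $C^1$ norm $O(1)$. Now apply \eqref{eq: Lie action}.
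\end{proof}

\subsection{Sums with bounded coefficients}
Define
\[
\gamma^\flat(\alpha,q)=\frac14-\frac{(\alpha-\frac12)_+}{\max(q,6)}.
\]
For $0<\alpha\le2$ and $2\le q\le\infty$ we have
\begin{equation}\label{eq: gap}
\gamma^\flat(\alpha,q)<\gamma(\alpha,q)\qquad\text{unless }(\alpha,q)=(\tfrac12,2)\text{ or }(2,2).
\end{equation}
Indeed, if $\alpha\le\frac12$ or $q=\infty$, then $\frac12-\frac\alpha q>\frac14$ except at $(\frac12,2)$. In the remaining cases
\[
\frac{\alpha-\frac12}{\max(q,6)}\ge\frac{\alpha-\frac12}{3q}\ge\frac{(\alpha-1)_+}{2q},
\]
and equality holds in both places only at $(2,2)$.

\begin{proposition}\label{prop: flat}
Let $u=\sum_{\cI}c_{m,k}\overline{v_{m,k}}$ with $|c_{m,k}|\le1$, and let $\nu$ be a measure of dimension $\alpha$ on $B_1$. Then
\begin{equation}\label{eq: flat}
\|\cP u\|_{L^q(\nu)}\lesssim_\e\la^{\gamma^\flat(\alpha,q)+\e}.
\end{equation}
If $\supp\nu$ is covered by $O(\la^{d/2})$ balls of radius $\la^{-1/2}$, then also
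\begin{equation}\label{eq: flat box}
\|\cP u\|_{L^q(\nu)}\lesssim_\e\la^{\gamma(\alpha,q)-\frac{1-d}4+\e}.
\end{equation}
\end{proposition}

\begin{proof}
Summing \eqref{eq: packet} over $k$ and then over $m$ gives $|\cP u|\lesssim\la^{1/4}$ on $B_3$. This proves \eqref{eq: flat} when $\alpha\le\frac12$.

Inserting a cutoff $\chi_\theta$ changes only the amplitude in \eqref{eq: packet}, and leaves $O(1)$ values of $m$. So $|\cP(\chi_\theta u)|\lesssim\la^{-1/4}$ on $B_3$. Since $\|u\|_2\lesssim\la^{1/2}$, Lemma~\ref{lem: decoupling} gives
\[
\|\cP u\|_{L^6(B_2)}\lesssim\la^{\frac16+\frac1{12}-\frac14+\e}=\la^\e.
\]
By elliptic regularity at scale $\la^{-1}$, we have $|\cP u(z)|^6\lesssim\la^2\int_{B(z,1/\la)}|\cP u|^6$. Integrating against $\nu$, we obtain
\[
\int|\cP u|^6d\nu\lesssim\la^{2-\alpha+6\e}.
\]
This is \eqref{eq: flat} for $q=6$ and $\alpha>\frac12$. The case $q<6$ follows from H\"older's inequality, and the case $q>6$ from the pointwise bound.

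For \eqref{eq: flat box}, let $\cI'$ be the set of $(m,k)\in\cI$ such that $|k-k_m(z)|\le\la^\e$ for some $z\in\supp\nu$. By \eqref{eq: packet}, the other indices contribute $O(\la^{-N})$ on $\supp\nu$. Since $k_m$ varies by $O(1)$ on a ball of radius $\la^{-1/2}$, we have $\#\cI'\lesssim\la^{(1+d)/2+\e}$. It remains to apply \eqref{eq: frame} and Lemma~\ref{lem: GMX} to the sum over $\cI'$.
\end{proof}

\section{Hecke operators on arithmetic hyperbolic surfaces}\label{sec: arithmetic}

\subsection{The arithmetic quotient}

\subsubsection{Hecke operators}
Let $\cO$ be an Eichler order, for instance a maximal order, in an indefinite quaternion division algebra over $\BQ$. Let $N_0$ be its reduced discriminant, and let $\cO(n)$ be the set of its elements of reduced norm $n$. After fixing a splitting over $\BR$, we map $\cO(n)$ to $G$ by dividing by $\sqrt n$. The lattice $\Gamma$ is the image of $\cO(1)$. For $(n,N_0)=1$, the unramified Hecke operators on $Y=\Gamma\backslash G$ are
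\[
T_nF(g)=\frac1{\sqrt n}\sum_{\gamma\in\cO(1)\backslash\cO(n)}F(\gamma g).
\]
They are self-adjoint, commute with $\rho$ and with each other, and preserve nonnegative functions. For primes $p\nmid N_0$,
\begin{equation}\label{eq: Hecke}
T_p^2=T_{p^2}+1,\qquad\|T_p\|+\|T_{p^2}\|\lesssim p .
\end{equation}

\subsubsection{The spectral decomposition}\label{sec: spectral}
We have $[H,E_\pm]=\pm E_\pm$ and $[E_+,E_-]=2H$. The Casimir operator is
\begin{equation}\label{eq: Casimir}
\cC=H^2+\tfrac12(E_+E_-+E_-E_+)=H^2-H+E_+E_-.
\end{equation}
By strong approximation and the Jacquet--Langlands correspondence,
\[
L^2(Y)=\BC\oplus\bigoplus_{j\ge1}\cV_j,
\]
where the closed $G$-invariant subspaces $\cV_j$ correspond to distinct cuspidal automorphic representations $\Pi_j$ of $\GL(2)$ over $\BQ$, with trivial central character and conductor dividing $N_0$. On $\cV_j$ the operator $\cC$ acts by a real scalar $\omega_j$, and $T_n$ acts by the Hecke eigenvalue $\la_j(n)\in\BR$ of $\Pi_j$. Integrating by parts in \eqref{eq: Casimir} gives
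\begin{equation}\label{eq: Casimir bound}
|\omega_j|\,\|F\|_2^2\le\|HF\|_2^2+\|E_+F\|_2^2+\|E_-F\|_2^2\qquad\text{for smooth }F\in\cV_j.
\end{equation}

At a prime where the quaternion algebra ramifies, $\Pi_j$ is a twist of the Steinberg representation, so $\Pi_j$ is not dihedral. By Gelbart and Jacquet \cite{GJ78}, the adjoint lift $\Ad\Pi_j$ is therefore a cuspidal representation of $\GL(3)$. Its Hecke eigenvalue at $p\nmid N_0$ is $\la_j(p^2)$. The analytic conductors of $\Pi_j$ and $\Ad\Pi_j$ are $O(1+|\omega_j|)$.

By Ramakrishnan \cite[Theorem 4.1.2]{Ram00}, two cuspidal representations with the same adjoint lift differ by a character twist. In our situation the character is at most quadratic and is unramified outside $N_0$. Hence the map $j\mapsto\Ad\Pi_j$ has fibers of size $O(1)$.

\subsection{Subsolutions}
The induction will pass through functions that are not Hecke eigenfunctions. We call a Lipschitz function $S\ge0$ on $Y$ a \emph{subsolution} if
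\[
S\le(T_p+T_{p^2})S\qquad\text{for every prime }p\nmid N_0.
\]

\begin{lemma}\label{lem: subsolution}
Let $\bF$ be a $C^1$ function on $Y$ with values in a Hilbert space, and suppose that $T_n\bF=\la(n)\bF$ for all $(n,N_0)=1$, with scalars $\la(n)$. Then the pointwise norm $|\bF|$ is a subsolution. Moreover, for every $Z$ in the Lie algebra of $G$ and every bounded self-adjoint operator $B$ on the Hilbert space,
\begin{equation}\label{eq: diamagnetic}
\big|Z|\bF|\big|\le|(Z+iB)\bF|\qquad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\bF\neq0$. The triangle inequality gives $|\la(n)||\bF|\le T_n|\bF|$. By \eqref{eq: Hecke} we have $\la(p^2)=\la(p)^2-1$, and so $|\la(p)|+|\la(p^2)|\ge1$. This proves the first claim. For the second, differentiate the identity $|\bF(g\exp yZ)|=|e^{iyB}\bF(g\exp yZ)|$ at $y=0$.
\end{proof}

\subsection{The amplifier and its exceptional spectrum}
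Fix $0<\kappa\le\frac1{10}$. Let $P=\la^\kappa$, and let $\cQ$ be the set of primes in $[P,2P]$. Following the use of primes and their squares in \cite{IS95}, but with positive coefficients, we set
\[
\cT=\frac1{\#\cQ}\sum_{p\in\cQ}(T_p+T_{p^2}).
\]
For large $\la$,
\begin{equation}\label{eq: amplifier}
\|\cT\|\lesssim\la^\kappa,\qquad\text{and}\qquad S\le\cT S\ \text{ for every subsolution }S.
\end{equation}
Let $\cT(j)$ be the eigenvalue of $\cT$ on $\cV_j$. We say that $j$ is \emph{exceptional} if $|\omega_j|\le\la^3$ and $|\cT(j)|\ge\la^{-\kappa^2}$.

\begin{proposition}\label{prop: exceptional}
The number of exceptional $j$ is $O_\kappa(\la^{200\kappa})$.
\end{proposition}

\begin{proof}
We use Linnik's method of applying the large sieve to a high power of a short sum, as in Duke and Kowalski \cite{DK00}. Let $\mathfrak F_d(Q)$ be the set of normalized unitary cuspidal representations of $\GL(d)$ over $\BQ$ with analytic conductor at most $Q$. Thorner and Zaman \cite[Theorem 1.1 and the first remark after it]{TZ21} prove that, for arbitrary coefficients $a_n$,
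\begin{equation}\label{eq: large sieve}
\sum_{\Pi\in\mathfrak F_d(Q)}\Big|\sum_{\substack{n\le N\\(n,\,\mathrm{cond}\,\Pi)=1}}a_n\la_\Pi(n)\Big|^2\lesssim_{d,\e}(NQ)^\e\big(N+Q^{d^2+3d}\big)\sum_{n\le N}|a_n|^2 .
\end{equation}
We take $d\in\{2,3\}$ and $Q=\la^4$, so that $Q^{d^2+3d}\le\la^{72}$. Let $k$ be the least integer with $P^k\ge\la^{72}$. It depends only on $\kappa$, and $P^k\le\la^{73}$.

If $j$ is exceptional, then one of $\Pi=\Pi_j$ and $\Pi=\Ad\Pi_j$ satisfies
\[
|s_1|\ge\tfrac12P^{-\kappa}\#\cQ,\qquad\text{where }s_i=\sum_{p\in\cQ}\la_\Pi(p)^i.
\]
The bound of Kim and Sarnak \cite{KS03} gives $|\la_\Pi(p)|\le3p^{7/32}$. Hence $s_2\lesssim P^{23/16}=o(s_1^2)$, and $|s_i|\le s_2^{i/2}=o(|s_1|^i)$ for $i\ge2$.

Let $a_n$ be the indicator function of the products of $k$ distinct primes from $\cQ$. Then $\sum a_n\la_\Pi(n)$ is the $k$-th elementary symmetric function of the numbers $\la_\Pi(p)$, $p\in\cQ$. By Newton's identities it equals $(1+o(1))s_1^k/k!$. Each $\Pi$ arises from $O(1)$ indices $j$, by Section~\ref{sec: spectral}. If $J$ is the number of exceptional indices, \eqref{eq: large sieve} with $N=(2P)^k$ therefore yields
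\[
J\,(P^{-\kappa}\#\cQ)^{2k}\lesssim\la^\e P^k(\#\cQ)^k.
\]
Since $\#\cQ\sim P/\log P$, we conclude that $J\lesssim\la^{146\kappa+2\e}$.
\end{proof}

\section{Estimates within a single representation}\label{sec: dispersion}

For $0<\sigma\le1$ we measure concentration by the norm
\[
\|F\|_{(\sigma)}=\sup_{|U|\le\sigma}\|F\|_{L^2(U)}.
\]
It is invariant under $\rho$, and H\"older's inequality gives
\begin{equation}\label{eq: Holder}
\|F\|_{(\sigma)}\le\sigma^{\frac12-\frac1p}\|F\|_p\qquad(p\ge2).
\end{equation}
For $l,t,\eta>0$, we denote the following statement by $\NC(l,t,\eta)$.

\begin{quote}
There is $\delta>0$ such that $\|S\|_{(\la^{-\eta})}\lesssim\la^{-\delta}$ for all $\la\ge2$ and all subsolutions $S$ with $\|S\|_2\le1$, $\|HS\|_2\le\la^l$ and $\|E_\pm S\|_2\le\la^t$.
\end{quote}

\noindent By homogeneity, the three hypotheses on $S$ need only hold up to constants. In this section we show that $\NC(l,\frac45t,\eta)$ controls vectors of the higher frequency $\la^t$, provided that they lie in a single space $\cV_j$.

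\subsection{Multipliers along the horocycle flow}
Let $D=-iE_+$, so that $\rho(n(x))=e^{ixD}$. By the \emph{spectrum} of $F\in L^2(Y)$ we mean the support of its spectral measure for $D$. The spectrum of a product of two bounded functions with compact spectra lies in the sum of their spectra. The operator $\rho(a(y))$ multiplies spectra by $e^{-y}$, commutes with $H$, and satisfies
\begin{equation}\label{eq: scaling}
\|E_\pm\rho(a(y))F\|_2=e^{\mp y}\|E_\pm F\|_2.
\end{equation}

For $m\in C_c^\infty(\BR)$, the operator $m(D)=\frac1{2\pi}\int\widehat m(x)\rho(n(x))\,dx$ preserves $C^\infty(Y)$ and each $\cV_j$. From
\[
\Ad(n(-x))H=H+xE_+,\qquad\Ad(n(-x))E_-=E_--2xH-x^2E_+
\]
we obtain
\begin{align}
Hm(D)&=m(D)H+Dm'(D),\label{eq: H commutator}\\
E_-m(D)&=m(D)E_-+2im'(D)H+iDm''(D).\label{eq: E commutator}
\end{align}
Thus commuting $H$ past a multiplier applies $\xi\partial_\xi$ to its symbol.

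\begin{lemma}\label{lem: dispersion relation}
Let $F\in\cV_j$ be smooth, with spectrum in $\{\Lambda/4\le|\xi|\le4\Lambda\}$. Then
\[
\|E_-F+i\omega_jD^{-1}F\|_2\le4\Lambda^{-1}\big(\|HF\|_2+\|H^2F\|_2\big).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq: H commutator} and \eqref{eq: E commutator} with symbols equal to one near the spectrum of $F$. This shows that the spectra of $HF$, $H^2F$ and $E_-F$ are contained in that of $F$. By \eqref{eq: Casimir} we have $iDE_-F=(\omega_j+H-H^2)F$, and we may apply $D^{-1}$ to both sides.
\end{proof}

\subsection{An $L^4$ estimate}
The next lemma is the square function argument of Fefferman and C\'ordoba \cite{Fef73,Cor82}, carried out along the horocycle flow.

\begin{lemma}\label{lem: L4}
Let $R$ be large and $\Lambda,M>0$. Let $u$ be a bounded Borel function on $Y$, with spectrum in one of the two intervals $\pm[\Lambda/4,4\Lambda]$. Put $r=R^{1/2}/\Lambda$, and suppose that
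\begin{equation}\label{eq: local energy}
\frac1r\int_{-r}^r|u(gn(x))|^2dx\le M^2\qquad\text{for all }g\in Y.
\end{equation}
Then, for either sign,
\[
\frac1R\int_0^R\|e^{\pm i\tau\Lambda/D}u\|_4^4\,d\tau\lesssim M^2\|u\|_2^2\log R .
\]
\end{lemma}

\begin{proof}
After applying some $\rho(a(y))$ we may assume that $\Lambda=1$, so that $r=R^{1/2}$. Write $\Phi(\xi)=\pm1/\xi$. With $\beta$ as in Section~\ref{sec: packets}, let
\[
u_k=\beta^2(rD-k)u,\qquad u_k(\tau)=e^{i\tau\Phi(D)}u_k,\qquad d_k=\Phi'(k/r).
\]
Then $u=\sum_ku_k$. Only integers $k$ of one sign with $|k|\sim r$ occur, and for these $|d_k-d_{k'}|\sim|k-k'|/r$. Put
\[
\varpi(x)=r^{-1}(1+|x|/r)^{-2},\qquad f_k(g)=\int|u_k(gn(x))|^2\varpi(x)\,dx,\qquad f=\sum_kf_k.
\]
We claim that
\begin{equation}\label{eq: energy density}
\|f\|_1\lesssim\|u\|_2^2,\qquad\|f\|_\infty\lesssim M^2.
\end{equation}
The first bound follows from the spectral theorem. For the second, note that
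\[
u_k(g)=\frac1{2\pi}\int u(gn(rx))\,\widehat{\beta^2}(x)\,e^{-ikx}dx.
\]
Split the integral into intervals of length $2\pi$, and use Bessel's inequality and \eqref{eq: local energy} on each of them. Since $\widehat{\beta^2}$ decays rapidly, we get $\sum_k|u_k(g)|^2\lesssim M^2$, and the claim follows.

Fix a Schwartz function $h$ such that $|h|\ge1$ on $[0,1]$ and $\widehat h$ has compact support. On $Y\times\BR$, the joint spectrum of $h(\tau/R)u_k(\tau)u_{k'}(\tau)$ for $(D,-i\partial_\tau)$ consists of points
\[
\Big(\xi+\xi',\ \pm\frac{\xi+\xi'}{\xi\xi'}+O(R^{-1})\Big),\qquad|r\xi-k|\le1,\quad|r\xi'-k'|\le1.
\]
Such a point determines $\xi\xi'$, and hence $(\xi-\xi')^2$, up to $O(R^{-1})$. It therefore determines $\{k,k'\}$ up to $O(1)$ choices. By orthogonality,
\begin{equation}\label{eq: square function}
\int_0^R\|e^{i\tau\Phi(D)}u\|_4^4\,d\tau\lesssim\sum_{k,k'}\int|h(\tau/R)|^2\int_Y|u_k(\tau)|^2|u_{k'}(\tau)|^2\,dg\,d\tau.
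\end{equation}

Let $\tilde\beta\in C_c^\infty((-2,2))$ equal one on $[-1,1]$. Two integrations by parts show that the kernel of $e^{i\tau\Phi(D)}\tilde\beta(rD-k)$ is $O((1+|\tau|/R)^2\varpi(x-\tau d_k))$. By Cauchy--Schwarz,
\[
|u_k(\tau)(g)|^2\lesssim(1+|\tau|/R)^4f_k(gn(\tau d_k)).
\]
Using the invariance of $dg$, we see that the $(k,k')$ term of \eqref{eq: square function} is bounded by a constant times
\begin{equation}\label{eq: pair}
\int_Yf_k(g)\int(1+|\tau|/R)^{-2}f_{k'}\big(gn(\tau(d_{k'}-d_k))\big)\,d\tau\,dg.
\end{equation}
We claim that the inner integral is $O(\int K(x)f_{k'}(gn(x))\,dx)$, where
\[
K(x)=\frac R{r+|x|}\Big(1+\frac{|x|}R\Big)^{-1}.
\]
If $k\ne k'$, put $d=|d_{k'}-d_k|$, so that $r^{-1}\lesssim d\lesssim1$. The substitution $x=\tau(d_{k'}-d_k)$ produces the weight
\[
\frac R{Rd+|x|}\Big(1+\frac{|x|}{Rd}\Big)^{-1}\lesssim K(x).
\]
If $k=k'$, the inner integral is $2Rf_k(g)$, and the claim holds because $f_k(gn(x))\sim f_k(g)$ for $|x|\le r$.

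Summing \eqref{eq: pair} over $k$ and $k'$, we bound \eqref{eq: square function} by a constant times $\|f\|_1\|f\|_\infty\int K$. Since $\int K\lesssim R\log R$, the lemma follows from \eqref{eq: energy density}.
\end{proof}

\subsection{Lowering the frequency}

\begin{proposition}\label{prop: lowering}
Let $t,\eta,\e>0$ and $0<l\le t/8$, and assume $\NC(l,\frac45t,\eta)$. Then there is $\delta_1>0$ with the following property. If $|\omega_j|\le\la^{21t/10}$ and $F\in\cV_j$ is a smooth function with
\begin{equation}\label{eq: hypotheses}
\|H^iF\|_2\lesssim\la^{il}\quad(i=0,1,2),\qquad\|E_\pm F\|_2\lesssim\la^t,
\end{equation}
then $\|F\|_{(\la^{-\eta-\e})}\lesssim\la^{-\delta_1}$.
\end{proposition}

\begin{proof}
Write $L=\la^l$ and $\omega=\omega_j$, and let $\delta$ be the exponent given by $\NC(l,\frac45t,\eta)$. We may assume that $\|F\|_2\le1$.

\medskip\noindent\emph{Step 1: dyadic decomposition.}
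Using a smooth dyadic partition of unity in $D$, write $F$ as the sum of a low piece with spectrum in $|\xi|\le2\la^{-t}$, a high piece with spectrum in $|\xi|\ge\la^{2t}$, and $O(\log\la)$ dyadic pieces. Each dyadic piece has spectrum in an interval $[\xi_0/2,2\xi_0]$ or its negative. The high piece has $L^2$ norm at most $\la^{-2t}\|E_+F\|_2\lesssim\la^{-t}$. By \eqref{eq: H commutator}, all other pieces satisfy the first set of bounds in \eqref{eq: hypotheses}.

The low piece $F_0$ satisfies $\|E_+F_0\|_2\lesssim\la^{-t}$, and \eqref{eq: E commutator} gives $\|E_-F_0\|_2\lesssim\la^tL$. By \eqref{eq: scaling}, both norms are $O(L)$ for a suitable translate $\rho(a(y))F_0$. By Lemma~\ref{lem: subsolution}, $\NC(l,\frac45t,\eta)$ applies to the absolute value of this translate. Hence $\|F_0\|_{(\la^{-\eta})}\lesssim\la^{-\delta}$.

It remains to treat one dyadic piece, which we again call $F$. After a translation by some $a(y)$, its spectrum lies in one of the intervals
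\[
\pm[\Lambda/2,2\Lambda],\qquad\Lambda=\max(|\omega|^{1/2},\la^{t/2}).
\]
Note that $L\le\Lambda^{1/4}$. By Lemma~\ref{lem: dispersion relation} we have $\|E_\pm F\|_2\lesssim\Lambda$. If $\Lambda=\la^{t/2}$, then $\NC(l,\frac45t,\eta)$ applies directly to $|F|$. So we may assume that $|\omega|=\Lambda^2$. Put
\[
R=\Lambda^{1/2},\qquad r=R^{1/2}/\Lambda=\Lambda^{-3/4}.
\]
Since $\Lambda\le\la^{21t/20}$, we have $r^{-1}\le\la^{4t/5}$.

\medskip\noindent\emph{Step 2: a subsolution of frequency $r^{-1}$.}
Fix a real even Schwartz function $w$ with $\|w\|_2=1$ and $\supp\widehat w\subset[-1,1]$. Let $w_r(x)=r^{-1/2}w(x/r)$, and define
\[
S(g)=\Big(\int|F(gn(x))|^2w_r(x)^2dx\Big)^{1/2}.
\]
Then $\|S\|_2=\|F\|_2\le1$. By Plancherel's theorem in $x$,
\[
S^2=\frac r{2\pi}\int|F_\zeta|^2d\zeta,\qquad F_\zeta=\widehat w(r(\zeta-D))F\in\cV_j.
\]
Here $F_\zeta=0$ unless $\Lambda/4\le|\zeta|\le4\Lambda$. Lemma~\ref{lem: subsolution}, applied to $\bF=(F_\zeta)_\zeta$, shows that $S$ is a subsolution. We now bound its derivatives.

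Since $a(y)n(x)=n(e^yx)a(y)$, we have
\[
S(ga(y))=\Big(\int|F(gn(x)a(y))|^2w_{re^y}(x)^2dx\Big)^{1/2}.
\]
The derivative of $w_{re^y}$ with respect to $y$ has $L^2$ norm $O(1)$. Differentiating at $y=0$ and integrating over $Y$, we obtain
\[
\|HS\|_2\le\|HF\|_2+O(1)\lesssim L.
\]

The spectrum of $F_\zeta$ lies within $r^{-1}$ of $\zeta$. Hence $\|(E_+-i\zeta)F_\zeta\|_2\le r^{-1}\|F_\zeta\|_2$, and \eqref{eq: diamagnetic} gives $\|E_+S\|_2\le r^{-1}$.

On the spectrum of $F_\zeta$ we also have $|\omega/\xi-\omega/\zeta|\lesssim r^{-1}$. Thus Lemma~\ref{lem: dispersion relation} gives
\[
\|(E_-+i\omega/\zeta)F_\zeta\|_2\lesssim r^{-1}\|F_\zeta\|_2+\Lambda^{-1}\big(\|HF_\zeta\|_2+\|H^2F_\zeta\|_2\big).
\]
The symbol $(\xi\partial_\xi)^i\widehat w(r(\zeta-\xi))$ is $O(\Lambda^{i/4})$ and is supported in $|\xi-\zeta|\le r^{-1}$. By \eqref{eq: H commutator} and the spectral theorem,
\[
r\int\|H^iF_\zeta\|_2^2\,d\zeta\lesssim(\Lambda^{1/4}+L)^{2i}\lesssim\Lambda^{i/2}\qquad(i=0,1,2).
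\]
Applying \eqref{eq: diamagnetic} with $B$ equal to multiplication by $\omega/\zeta$, we get $\|E_-S\|_2\lesssim r^{-1}$.

We may therefore apply $\NC(l,\frac45t,\eta)$ to $S$. Let $M=\la^{\eta/2}$ and $U=\{S>M\}$. Then $|U|\le\la^{-\eta}$, and so
\begin{equation}\label{eq: heavy set}
\int_US^2\lesssim\la^{-2\delta}.
\end{equation}

\medskip\noindent\emph{Step 3: removing the heavy part.}
Define
\[
\theta(g)=\int1_{Y\setminus U}(gn(y))\,w_r(y)^2dy,\qquad u=\theta F.
\]
Then $0\le\theta\le1$, and the spectrum of $\theta$ lies in $[-2/r,2/r]$. So $u$ has spectrum in one of the intervals $\pm[\Lambda/4,4\Lambda]$. By Fubini's theorem and \eqref{eq: heavy set},
\begin{equation}\label{eq: F minus u}
\|F-u\|_2^2\le\int_Y(1-\theta)|F|^2=\int_US^2\lesssim\la^{-2\delta}.
\end{equation}
For $|x|\le r$ we have $|w((y-x)/r)|\lesssim(1+|y|/r)^{-2}$. Writing $w^2=|w|^{1/2}|w|^{3/2}$ and using Cauchy--Schwarz, we find for such $x$ that
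\[
\theta(gn(x))^2\lesssim\int1_{Y\setminus U}(gn(y))\,w_r(y-x)^2(1+|y|/r)^{-2}dy.
\]
Multiplying by $|F(gn(x))|^2$ and integrating in $x$ gives
\[
\int_{-r}^r|u(gn(x))|^2dx\lesssim\int(1_{Y\setminus U}S^2)(gn(y))\,(1+|y|/r)^{-2}dy\lesssim rM^2.
\]
Let $W_\tau=\exp(-i\tau\omega\Lambda^{-1}D^{-1})$. Since $\omega\Lambda^{-1}=\pm\Lambda$, Lemma~\ref{lem: L4} provides $\tau_0\in[0,R]$ with
\begin{equation}\label{eq: good time}
\|W_{\tau_0}u\|_4^4\lesssim\la^\eta\log\la.
\end{equation}

\medskip\noindent\emph{Step 4: comparison with a right translation.}
For $0\le\tau\le R$ and $|\xi|\sim\Lambda$, each application of $\xi\partial_\xi$ to the symbol of $W_\tau$ costs a factor $O(R)$. So \eqref{eq: H commutator} gives $\|H^iW_\tau F\|_2\lesssim R^i$ for $i\le2$. By Lemma~\ref{lem: dispersion relation},
\[
\big\|\partial_\tau\big(\rho(\bar n(-\tau/\Lambda))W_\tau F\big)\big\|_2=\Lambda^{-1}\|(E_-+i\omega D^{-1})W_\tau F\|_2\lesssim R^2\Lambda^{-2}.
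\]
Integrating over $[0,\tau_0]$ yields
\[
\|F-\rho(\bar n(-\tau_0/\Lambda))W_{\tau_0}F\|_2\lesssim R^3\Lambda^{-2}=\Lambda^{-1/2}\le\la^{-t/4}.
\]
Now let $\sigma=\la^{-\eta-\e}$. The norm $\|\cdot\|_{(\sigma)}$ is invariant under $\rho$, and $W_{\tau_0}$ preserves $L^2$ norms. By \eqref{eq: Holder}, \eqref{eq: F minus u} and \eqref{eq: good time},
\begin{align*}
\|F\|_{(\sigma)}&\le\sigma^{1/4}\|W_{\tau_0}u\|_4+\|F-u\|_2+O(\la^{-t/4})\\
&\lesssim\la^{-\e/4}(\log\la)^{1/4}+\la^{-\delta}+\la^{-t/4}.
\end{align*}
Summing over the pieces from Step 1 proves the proposition with any $\delta_1<\min(\e/4,\delta,t/4)$.
\end{proof}

\section{Proof of Theorem~\ref{thm: nonconcentration}}\label{sec: proof nonconcentration}

The amplifier reduces a general subsolution to a few spaces $\cV_j$. This gives the inductive step.

\begin{proposition}\label{prop: induction}
Let $0<t\le1$ and $l,\eta,\e>0$, with $l+\e\le t/8$. Then $\NC(l+\e,\frac45t,\eta)$ implies $\NC(l,t,\eta+2\e)$.
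\end{proposition}

\begin{proof}
Let $S$ be a subsolution with $\|S\|_2\le1$, $\|HS\|_2\le\la^l$ and $\|E_\pm S\|_2\le\la^t$. Put
\[
\sigma=\la^{-\eta-\e},\qquad f=(S-\sigma^{-1/2})_+.
\]
The function $f$ vanishes outside a set of measure $\sigma$, and it satisfies the same three bounds as $S$. Since $S\le f+\sigma^{-1/2}$, we have
\[
\|S\|_{(\la^{-\eta-2\e})}\le\|f\|_2+\la^{-\e/2}.
\]
So it suffices to show that $\|f\|_2$ is polynomially small. Let $\cT$ be the amplifier, with $\kappa$ to be chosen. By \eqref{eq: amplifier} and the positivity of $f$,
\begin{equation}\label{eq: amplification}
\|f\|_2^2\le\langle f,S\rangle\le\langle f,\cT S\rangle=\langle\cT f,S\rangle\le\|\cT f\|_2.
\end{equation}

Choose $\tilde f\in C^\infty(Y)$ within $\la^{-1}$ of $f$ in the Sobolev space $W^{1,2}(Y)$. Let $f_0$ be its mean, and let $f_j$ be its projection to $\cV_j$. By Cauchy--Schwarz,
\begin{equation}\label{eq: constant}
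|f_0|^2\lesssim\sigma+\la^{-2}.
\end{equation}
The projections commute with $H$ and $E_\pm$. Hence \eqref{eq: Casimir bound} gives $\sum_j|\omega_j|\|f_j\|_2^2\lesssim\la^{2t}$, and therefore
\begin{equation}\label{eq: tail}
\sum_{|\omega_j|>\la^{21t/10}}\|f_j\|_2^2\lesssim\la^{-t/10}.
\end{equation}

Next suppose that $|\omega_j|\le\la^{21t/10}$. Let $L=\la^{l+\e}$, fix $\varphi\in C_c^\infty(\BR)$ of integral one, and put
\[
F=\int\rho(a(y))f_j\;L\varphi(Ly)\,dy\in\cV_j.
\]
Then $\|F-f_j\|_2\lesssim L^{-1}\|Hf_j\|_2\lesssim\la^{-\e}$. Integration by parts gives $\|H^iF\|_2\lesssim L^i$, and \eqref{eq: scaling} gives $\|E_\pm F\|_2\lesssim\la^t$. By Proposition~\ref{prop: lowering}, with $l+\e$ in place of $l$, we have $\|F\|_{(\sigma)}\lesssim\la^{-\delta_1}$. As $f$ vanishes outside a set of measure $\sigma$, it follows that
\begin{equation}\label{eq: one component}
\|f_j\|_2^2=\langle f_j,\tilde f\rangle\le\|f_j\|_{(\sigma)}\|f\|_2+O(\la^{-1})\lesssim\la^{-\delta_2},
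\end{equation}
where $\delta_2=\min(\delta_1,\e,t/10)$. Note that $\delta_2$ does not depend on $\kappa$.

We now expand $\|\cT\tilde f\|_2^2$ spectrally. The indices with $|\omega_j|\le\la^{21t/10}$ that are not exceptional contribute $O(\la^{-2\kappa^2})$. For all other terms we use $\|\cT\|\lesssim\la^\kappa$, together with \eqref{eq: constant}, \eqref{eq: tail}, or \eqref{eq: one component} and Proposition~\ref{prop: exceptional}. The difference $f-\tilde f$ is handled by the same operator bound. The result is
\[
\|\cT f\|_2^2\lesssim\la^{-2\kappa^2}+\la^{202\kappa-\delta_2}.
\]
We take $\kappa=\delta_2/400$. Then \eqref{eq: amplification} gives $\|f\|_2\lesssim\la^{-\kappa^2/2}$.
\end{proof}

To start the induction, recall that $Y$ is a compact three-dimensional manifold, so that $W^{1,2}(Y)$ embeds in $L^6(Y)$. If $l\le t$ and $S$ is as in the statement $\NC(l,t,\eta)$, then \eqref{eq: Holder} gives $\|S\|_{(\la^{-\eta})}\lesssim\la^{t-\eta/3}$. Hence
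\begin{equation}\label{eq: base}
\NC(l,t,\eta)\text{ holds whenever }l\le t<\eta/3.
\end{equation}

Now let $\eta>0$ be given, and put $t_i=(4/5)^i$. Choose $n\ge1$ with $t_n<\eta/6$, and let $\e=t_n/(8(n+1))$. We claim that
\[
\NC\big((i+1)\e,\ t_i,\ \tfrac\eta2+2(n-i)\e\big)
\]
holds for $0\le i\le n$. For $i=n$ this follows from \eqref{eq: base}. For $i<n$ we have $(i+2)\e\le t_i/8$, so Proposition~\ref{prop: induction} deduces the case $i$ from the case $i+1$. Since $2n\e<\eta/2$, the case $i=0$ implies $\NC(\e,1,\eta)$.

Finally, let $F$ be as in Theorem~\ref{thm: nonconcentration}, where $\delta$ is the smaller of $\e$ and the exponent in $\NC(\e,1,\eta)$. By Lemma~\ref{lem: subsolution}, the function $S=|F|$ is a subsolution with
\[
\|HS\|_2\le\|(H-i\tau)F\|_2\le\la^\e,\qquad\|E_\pm S\|_2\le\la.
\]
The theorem now follows from $\NC(\e,1,\eta)$. None of the exponents chosen above depends on $X$.\qed

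\section{Proof of Theorems~\ref{thm: main} and~\ref{thm: critical}}\label{sec: proof main}

We regard $\psi$ as a unit vector in $L^2(Y)$. It generates a copy of $\pi_\la$, so there is a $G$-equivariant isometry $\iota:L^2(\BR)\to L^2(Y)$ with $\iota(e_i)=\psi$. Every function in its image is a Hecke eigenfunction. Smooth vectors are mapped to smooth functions, and for each $g$ the functional $v\mapsto\iota(v)(g)$ is a distribution on $\BR$.

Let $\omega_0\in G$ be the rotation $z\mapsto-1/z$. By the choice of $\chi$, we have $e_z=\chi e_z+\pi_\la(\omega_0)(\chi e_{\omega_0z})$. Since $\iota(e_z)(g)=\psi(gz)$, this gives
\begin{equation}\label{eq: two charts}
\psi(gz)=\Psi_g(z)+\Psi_{g\omega_0}(\omega_0z),\qquad\text{where }\Psi_g(z)=\iota(\chi e_z)(g).
\end{equation}
Expanding $\chi e_z$ by \eqref{eq: frame}, we obtain the wave packet decomposition
\begin{equation}\label{eq: expansion}
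\Psi_g=\sum_{|m|\le3\la^{1/2}}\ \sum_{k\in\BZ}c_{m,k}(g)\,\cP\overline{v_{m,k}},\qquad c_{m,k}=\iota(v_{m,k}).
\end{equation}

Fix $\eta>0$, and let $\delta=\delta(\eta)$ be given by Theorem~\ref{thm: nonconcentration}. For $(m,k)\in\cI$, let $c^\sharp_{m,k}$ equal $c_{m,k}$ on the set where $|c_{m,k}|>\la^\eta$, and zero elsewhere. Put $c^\flat_{m,k}=c_{m,k}-c^\sharp_{m,k}$. Since $\|c_{m,k}\|_2\le1$, the set in question has measure at most $\la^{-2\eta}$. By Lemma~\ref{lem: localized}, Theorem~\ref{thm: nonconcentration} applies to a fixed multiple of a right translate of $c_{m,k}$. Therefore
\[
\int_Y|c^\sharp_{m,k}|^2\lesssim\la^{-\delta}\qquad\text{uniformly for }(m,k)\in\cI.
\]
It follows that the nonnegative function
\[
\Xi(g)=\la^{\delta-1}\sum_{\cI}|c^\sharp_{m,k}(g)|^2+\la^{-1/2}\sum_{|m|\le3\la^{1/2}}\ \sum_{k\in\BZ}\frac{|c_{m,k}(g)|^2}{(1+|k|)^2}
\]
has integral $O(1)$ over $Y$.

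Cover $X$ by the images of $O(1)$ balls $B(z_0,\frac12)\subset\BH$. It suffices to estimate $\psi$ on each of them. The elements $g\in G$ with $gi\in B(z_0,\frac12)$ project to a subset of $Y$ of measure $\gtrsim1$. We may therefore choose one such $g$ with
\[
\Xi(g)+\Xi(g\omega_0)\lesssim1.
\]
For this $g$ we have $B(z_0,\frac12)\subset gB_1$. Lift $\mu$ to $\BH$, pull it back by $g$, and restrict it to $B_1$. The resulting measure satisfies \eqref{eq: Frostman} with constant $O(C_\mu)$, and in the case of Theorem~\ref{thm: critical} it also inherits the covering hypothesis. The same is true of its image under $\omega_0$, which preserves $B_1$. By \eqref{eq: two charts}, we are reduced to bounding $\|\Psi_g\|_{L^q(\nu)}$ for such a measure $\nu$ on $B_1$, under the assumption that $\Xi(g)\lesssim1$.

The second term of $\Xi$ shows that $|c_{m,k}(g)|\lesssim\la^{1/4}(1+|k|)$. If a term of \eqref{eq: expansion} has $(m,k)\notin\cI$, then $|k|>C_0\la^{1/2}$ and $|k-k_m(z)|\ge|k|/2$ on $B_1$. By \eqref{eq: packet}, these terms contribute $O(\la^{-N})$ in total. Thus on $B_1$,
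\[
\Psi_g=\cP u^\flat+\cP u^\sharp+O(\la^{-N}),
\]
where
\[
u^\flat=\sum_{\cI}c^\flat_{m,k}(g)\overline{v_{m,k}},\qquad u^\sharp=\sum_{\cI}c^\sharp_{m,k}(g)\overline{v_{m,k}}.
\]
The first term of $\Xi$ and \eqref{eq: frame} give $\|u^\sharp\|_2^2\lesssim\la^{1-\delta}$. By Lemma~\ref{lem: GMX},
\[
\|\cP u^\sharp\|_{L^q(\nu)}\lesssim\la^{\gamma(\alpha,q)-\frac\delta2+\e}.
\]
The coefficients of $u^\flat$ are at most $\la^\eta$, so Proposition~\ref{prop: flat} applies to $\la^{-\eta}u^\flat$. Using \eqref{eq: flat}, we conclude that
\[
\|\psi\|_{L^q(\mu)}\lesssim\la^{\gamma^\flat(\alpha,q)+\eta+\e}+\la^{\gamma(\alpha,q)-\frac{\delta(\eta)}2+\e}.
\]
By \eqref{eq: gap}, Theorem~\ref{thm: main} follows on taking $\eta=\frac12(\gamma(\alpha,q)-\gamma^\flat(\alpha,q))$ and then $\e$ small.

Under the hypotheses of Theorem~\ref{thm: critical} we use \eqref{eq: flat box} instead of \eqref{eq: flat}. Since $\gamma(\frac12,2)=\frac14$, we obtain
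\[
\|\psi\|_{L^2(\mu)}\lesssim\la^{\frac14-\frac{1-d}4+\eta+\e}+\la^{\frac14-\frac{\delta(\eta)}2+\e}.
\]
Taking $\eta=(1-d)/8$ and then $\e$ small proves Theorem~\ref{thm: critical}.\qed

\end{document}
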